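\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{mathtools}
\usepackage{xcolor}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cemph}[1]{\emph{\color{red}#1}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\B{\mathbb{B}}
\newcommand\CK{\mathcal{K}}
\newcommand\eps{\varepsilon}
\newcommand\gauge[1]{\left\| #1 \right\|}
\DeclareMathOperator{\dens}{dens}

\title[Means of Convex Bodies in Nonseparable Spaces]{Means of Convex Bodies in Nonseparable Spaces: Smooth and Polyhedral Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

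\begin{abstract}
We show that in a weakly compactly generated Banach space with an equivalent $C^k$-smooth norm, $k \in \N \cup \{\infty\}$, every bounded convex body can be approximated by $C^k$-smooth ones. In particular, every equivalent norm on a Hilbert space of any density is a limit of $C^\infty$-smooth norms, which answers a long-standing question in renorming theory. The same argument shows that polyhedral bodies are dense in every weakly compactly generated space that contains one. The approximating bodies are means of transfinite families of cylinders, and the error is controlled through covering radii. As consequences, we obtain smooth approximations of convex functions and, in Hilbert spaces, $C^\infty$-approximations that preserve the Lipschitz constant of the gradient.
\end{abstract}

\maketitle

\section{Introduction and Results}

Approximation by smooth bodies or by polytopes is among the oldest techniques of convex geometry. In an infinite-dimensional Banach space, neither kind of body needs to exist. The approximation problem of renorming theory asks whether this is the only obstruction: if a Banach space has one equivalent $C^k$-smooth norm, can each of its equivalent norms be approximated by $C^k$-smooth norms, uniformly on bounded sets? We refer to \cite{DGZ,GMZ,HaJo} for the problem and its background.

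For separable spaces, the answer is affirmative. Deville, Fonf, and H\'ajek proved this for many classical spaces in \cite{DFH1} and settled the polyhedral counterpart in \cite{DFH2}. The general separable case is due to H\'ajek and Talponen \cite{HaTa}.

Without separability, the situation depends on $k$. For $k=1$, averaging dual norms solves the problem whenever the dual space has a locally uniformly rotund dual norm (see \cite[Chapter~II]{DGZ}). Recent quantitative results on first-order smoothness can be found in \cite{ChHeLiYu,FaHuBaLi}. For $k \geq 2$, the known results concern special spaces or special norms. Bible and Smith \cite{BiSm} obtained $C^\infty$-smooth and polyhedral approximations of all norms on $c_0(\Gamma)$. Smith and Troyanski \cite{SmTr} extended this to certain spaces with long symmetric bases and to certain spaces of continuous functions. In weakly compactly generated spaces with a $C^k$-smooth norm, H\'ajek and Proch\'azka \cite{HaPr} constructed a locally uniformly rotund norm that is a limit of $C^k$-smooth norms. Dantas, H\'ajek, and Russo \cite{DaHaRu} approximated arbitrary norms on suitable dense subspaces. To the best of our knowledge, the problem has remained open for $k \geq 2$ even in the Hilbert space $\ell_2(\omega_1)$. We solve it for all $k$ and all weakly compactly generated spaces.

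To state the results, we fix some notation. Throughout, $X$ is a real Banach space with dual $X^*$, and $\dens(X)$ is the least cardinality of a dense subset. The space $X$ is \cemph{weakly compactly generated} (WCG) if it is the closed linear span of a weakly compact set. All separable spaces, all reflexive spaces, and all spaces $c_0(\Gamma)$ are WCG.

We write $\CK_0(X)$ for the set of \cemph{(convex) bodies}, that is, closed bounded convex subsets of $X$ with $0$ in their interior. The subset $\CK_s(X)$ consists of the \cemph{symmetric} bodies $K=-K$, which are the unit balls of the equivalent norms. For a closed convex set $C$ with $0$ in its interior, the \cemph{gauge function} and the \cemph{support function} are
\[
    \gauge{x}_C \coloneqq \inf \{ \lambda > 0 : x \in \lambda C \}
    \quad \text{and} \quad
    h_C(f) \coloneqq \sup \{ f(x) : x \in C \}
\]
for $x \in X$ and $f \in X^*$. For $k \in \N \cup \{\infty\}$, a body is \cemph{$C^k$-smooth} if its gauge function is $k$ times continuously Fr\'echet differentiable on $X \setminus \{0\}$. It is \cemph{polyhedral} if it meets every finite-dimensional subspace in a polytope. We measure approximation as Brandenberg and Grundbacher do in \cite{BrGr}.

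\begin{definition}
For $K,L \in \CK_0(X)$, the \cemph{covering radius} and the \cemph{covering distance} are
\[
    R_0(K,L) \coloneqq \inf \{ \lambda > 0 : K \subset \lambda L \}
    \quad \text{and} \quad
    R_0^{\max}(K,L) \coloneqq \max \{ R_0(K,L), R_0(L,K) \}.
\]
\end{definition}

We have $R_0^{\max}(K_n,K) \to 1$ precisely if $\gauge{\cdot}_{K_n} \to \gauge{\cdot}_K$ uniformly on bounded sets. Our main result reads as follows.

\begin{theorem}
\label{thm:smooth}
Let $k \in \N \cup \{\infty\}$ and let $X$ be a WCG space with an equivalent $C^k$-smooth norm. Then for all $K \in \CK_0(X)$ and $\eps > 0$ there is a $C^k$-smooth $M \in \CK_0(X)$ with
\[
    K \subset M \subset (1+\eps) K.
\]
If $K$ is symmetric, then $M$ can be chosen symmetric.
\end{theorem}

The theorem applies, for example, to $L_p(\nu)$ for every measure $\nu$ and $1<p<\infty$. Here one may take $k = \infty$ if $p$ is an even integer, and any $k<p$ otherwise (see \cite[Section~V.1]{DGZ}). For $c_0(\Gamma)$, it recovers the smooth approximation in \cite{BiSm}. In a Hilbert space, we can smooth a body and its \cemph{polar} $M^\circ \coloneqq \{ u : h_M(u) \leq 1 \}$ at the same time.

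\begin{corollary}
\label{cor:hilbert}
Let $H$ be a Hilbert space, $K \in \CK_0(H)$, and $\eps > 0$. Then there is $M \in \CK_0(H)$ with $K \subset M \subset (1+\eps)K$ such that $M$ and $M^\circ$ are both $C^\infty$-smooth. If $K$ is symmetric, then $M$ can be chosen symmetric.
\end{corollary}

The proof of Theorem~\ref{thm:smooth} also carries the polyhedral approximation theorems of \cite{BiSm,DFH2} over to all WCG spaces.

\begin{theorem}
\label{thm:polyhedral}
Let $X$ be a WCG space with an equivalent polyhedral norm. Then for all $K \in \CK_0(X)$ and $\eps > 0$ there is a polyhedral $M \in \CK_0(X)$ with $K \subset M \subset (1+\eps) K$. If $K$ is symmetric, then $M$ can be chosen symmetric.
\end{theorem}

Adding one dimension turns Theorem~\ref{thm:smooth} into a statement about convex functions.

\begin{theorem}
\label{thm:functions}
Let $X$ and $k$ be as in Theorem~\ref{thm:smooth}, let $U \subset X$ be non-empty, bounded, and convex, and let $F \colon U \to \R$ be convex and Lipschitz. Then for every $\eps > 0$ there is a convex Lipschitz function $\widetilde{F} \in C^k(X)$ with $|F - \widetilde{F}| \leq \eps$ on $U$.
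\end{theorem}

In Hilbert spaces, this leads to a smoothing result for functions that need not be convex.

\begin{corollary}
\label{cor:gradient}
Let $H$ be a Hilbert space with unit ball $\B$, and let $F \in C^1(H)$ have an $\ell$-Lipschitz gradient, $\ell > 0$. Then for all $r,\eps > 0$ there is $\widetilde{F} \in C^\infty(H)$ with an $\ell$-Lipschitz gradient such that
\[
    |F - \widetilde{F}| + |\nabla F - \nabla \widetilde{F}| \leq \eps
    \quad \text{on } r\B.
\]
If $F$ is convex, then $\widetilde{F}$ can be chosen convex.
\end{corollary}

Our smoothing step parallels the treatment of $p$-means in \cite{BrGr}. There, the intersection of two bodies is the end point of a scale of means, polarity exchanges means of gauge functions with means of support functions, and the covering radius measures the loss in passing from one mean to another. For instance, for $p \geq 1$ and $K,L \in \CK_0(\R^n)$, the body with gauge function $( \frac{1}{2}\gauge{\cdot}_K^p + \frac{1}{2}\gauge{\cdot}_L^p )^{1/p}$ lies between $K \cap L$ and $2^{1/p}(K \cap L)$; the exact factor is given in \cite[Theorem~1.6~(i)]{BrGr}. Unlike the intersection, this mean is smooth whenever $K$ and $L$ are.

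Similarly, we write a body approximately as an intersection of simpler sets and then replace the intersection by a mean. For $m$ sets, however, the above factor becomes $m^{1/p}$, and we need uncountably many. The main task is therefore to find a family of which only finitely many members matter near any given point. We obtain it from the harmonic means with gauge functions
\[
    g_\alpha(x) = \gauge{P_\alpha x}_K + \eps \, |x - P_\alpha x|.
\]
Here $|\cdot|$ is a smooth norm, and $(P_\alpha)$ is a transfinite chain of projections that are contractive for the body $K$ to be approximated. After $K$ has been adjusted by a mean on the polar side, the maximum of $g_\alpha(x)$ over all $\alpha$ is always attained next to a jump of $\alpha \mapsto P_\alpha x$ (Lemma~\ref{lem:jump}). Since only finitely many jumps exceed a given size, this yields the required local finiteness.

Several ingredients are borrowed. Perturbing a norm by remainder terms $x - P_n x$ is an idea from the separable theory \cite{DFH1,HaTa}. Marking a maximizing index by a non-zero coordinate of a $c_0$-valued map, and then smoothing by a locally finite sum, is the method of Talagrand operators \cite{Hay,Ta}. Induction along projectional resolutions was used for smooth approximation in \cite{HaPr}. The new step is Lemma~\ref{lem:jump}, which makes these tools apply to arbitrary norms.

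The paper is organized as follows. Section~\ref{sec:prelim} contains the remaining notation and the results we quote. In Section~\ref{sec:families}, we construct means of infinite families and bound their covering radii. The families themselves are built in Section~\ref{sec:cylinders}. We prove Theorems~\ref{thm:smooth}, \ref{thm:polyhedral}, and~\ref{thm:functions} in Section~\ref{sec:approx}, and the two corollaries in Section~\ref{sec:hilbert}.

\section{Preliminaries}
\label{sec:prelim}

We treat the smooth and the polyhedral case together. Accordingly, \cemph{regular} means either $C^k$-smooth for one fixed $k \in \N \cup \{\infty\}$ throughout, or polyhedral throughout. A continuous seminorm $s$ is called regular if, in the smooth case, it is of class $C^k$ on $\{ s > 0 \}$, and if, in the polyhedral case, its restriction to every finite-dimensional subspace is a maximum of finitely many linear functionals. Thus, a symmetric body is regular if and only if its gauge function is. Positive multiples of regular seminorms and their compositions with bounded linear operators are again regular.

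Let $p \geq 1$ and $\lambda_1, \ldots, \lambda_m > 0$, and let $C_1, \ldots, C_m$ be closed convex sets with $0$ in their interior. Their weighted \cemph{lower $(-p)$-mean} is the closed convex set with gauge function $( \sum_j \lambda_j \gauge{\cdot}_{C_j}^p )^{1/p}$. For $p = 1$, we call it their weighted \cemph{harmonic mean}. If the $C_j$ are bodies, their weighted \cemph{upper $p$-mean} is
\[
    \Big\{ x \in X : f(x) \leq \Big( \sum_j \lambda_j h_{C_j}(f)^p \Big)^{1/p} \text{ for all } f \in X^* \Big\}.
\]
These means go back to Firey \cite{Fi1,Fi2}, and the terminology follows \cite{BrGr}. We do not require the weights to add up to $1$.

A norm $h$ is \cemph{locally uniformly rotund} (LUR) if $h(f) = 1$, $h(f_n) \leq 1$, and $h(f+f_n) \to 2$ imply $h(f - f_n) \to 0$. The same then holds for nets. Equivalently,
\begin{equation}
\label{eq:LUR}
    2h(f)^2 + 2h(f_n)^2 - h(f+f_n)^2 \to 0
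    \quad \text{implies} \quad
    h(f - f_n) \to 0
\end{equation}
for all $f$ and $(f_n)$; see \cite[Section~II.1]{DGZ}.

Let $X$ be nonseparable, let $\mu$ be the first ordinal of cardinality $\dens(X)$, and let $\gauge{\cdot}$ be an equivalent norm. A \cemph{projectional resolution} for $\gauge{\cdot}$ is a family $(P_\alpha)_{0 \leq \alpha \leq \mu}$ of linear projections on $X$ such that
\begin{enumerate}[(P1)]
\item $P_0 = 0$, $P_\mu$ is the identity, and $\gauge{P_\alpha x} \leq \gauge{x}$ for all $\alpha$ and $x$,
\item $P_\alpha P_\beta = P_\beta P_\alpha = P_\alpha$ for $\alpha \leq \beta$,
\item $\dens(P_\alpha X) < \dens(X)$ for $\alpha < \mu$, and
\item $\alpha \mapsto P_\alpha x$ is continuous from $[0,\mu]$ with the order topology to $X$ with the norm topology for every $x \in X$.
\end{enumerate}
The indices usually start at $\omega$; we have shifted them and added $P_0$. For $\alpha < \mu$, we write $Q_\alpha \coloneqq P_{\alpha+1} - P_\alpha$.

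The next proposition lists the results from Banach space theory that we use. Recall that $X$ is an \cemph{Asplund space} if all its separable subspaces have separable duals.

\begin{proposition}
\label{prop:known}
Let $X$ be a Banach space.
\begin{enumerate}[(i)]
\item If $X$ is separable and $\CK_s(X)$ contains a regular body, then the regular bodies are dense in $\CK_s(X)$ with respect to $R_0^{\max}$.
\item If $\CK_s(X)$ contains a regular body, then $X$ is an Asplund space.
\item If $X$ is a WCG Asplund space, then $h_L$ is LUR for some $L \in \CK_s(X)$.
\item If $X$ is WCG and nonseparable, then every equivalent norm on $X$ has a projectional resolution.
\end{enumerate}
\end{proposition}

Part (i) is the main result of \cite{HaTa} in the smooth case, and is proved in \cite{DFH2} in the polyhedral case. For (ii), see \cite[Section~II.5]{DGZ} and \cite{Fo}, respectively. Part (iii) is due to Fabian \cite{Fa}, and (iv) to Amir and Lindenstrauss \cite{AmLi}; both can also be found in \cite[Chapters~VI and~VII]{DGZ}.

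We close this section with three standard lemmas. The first is the adjustment on the polar side mentioned in the introduction.

\begin{lemma}
\label{lem:upper_mean}
Let $K,L \in \CK_s(X)$ with $h_L$ LUR. For $\lambda \in (0,1)$, let $K_\lambda$ be the upper $2$-mean of $K$ and $L$ with weights $1-\lambda$ and $\lambda$. Then $h_{K_\lambda}$ is LUR, and $R_0^{\max}(K,K_\lambda) \to 1$ as $\lambda \to 0$.
\end{lemma}

\begin{proof}
The function $h \coloneqq ( (1-\lambda) h_K^2 + \lambda h_L^2 )^{1/2}$ is a weak$^*$ lower semicontinuous equivalent norm on $X^*$, so $h = h_{K_\lambda}$. The expression on the left of \eqref{eq:LUR} is non-negative for every norm and is linear in the square of the norm. Hence, if it tends to $0$ for $h$, then it does so for $h_L$, and $h$ is LUR. With $R \coloneqq R_0^{\max}(K,L)$, the second claim follows from
\[
    \sqrt{1-\lambda} \, h_K \leq h \leq \sqrt{1-\lambda+\lambda R^2} \, h_K. \qedhere
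\]
\end{proof}

\begin{lemma}
\label{lem:c0}
Let $(P_\alpha)$ be a projectional resolution, $x \in X$, and $\theta > 0$. Then $\gauge{Q_\alpha x} \geq \theta$ holds for only finitely many $\alpha$.
\end{lemma}

\begin{proof}
Otherwise, it holds along a sequence $\alpha_1 < \alpha_2 < \ldots$ with supremum $\beta \leq \mu$. By (P4), both $P_{\alpha_m} x$ and $P_{\alpha_m+1} x$ converge to $P_\beta x$, which is a contradiction.
\end{proof}

\begin{lemma}
\label{lem:implicit}
Let $\Phi \colon X \to [0,\infty]$ be convex and $c > \Phi(0)$. Suppose that $M \coloneqq \{ \Phi \leq c \}$ is a body and that $\Phi$ is finite and of class $C^k$ on an open set containing $M$. Then $M$ is $C^k$-smooth.
\end{lemma}

\begin{proof}
Let $x \neq 0$, $t \coloneqq \gauge{x}_M$, and $z \coloneqq x/t$. As $z$ is a boundary point of $M$ and $\Phi$ is continuous at $z$, we have $\Phi(z) = c$. By convexity, $\Phi'(z) z \geq \Phi(z) - \Phi(0) > 0$. Thus, the implicit function theorem applies to the equation $\Phi(y/s) = c$ at $(y,s) = (x,t)$. The continuous solution $s = \gauge{y}_M$ must agree near $x$ with the local $C^k$-solution.
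\end{proof}

Finally, we fix a convex, non-decreasing, $1$-Lipschitz function $\sigma \in C^\infty(\R)$ with $\sigma(t) = 0$ for $t \leq \frac{1}{2}$ and $\sigma(t) = t - \frac{3}{4}$ for $t \geq 1$. It can be obtained by mollifying $\max \{ t - \frac{3}{4}, 0 \}$. For $w > 0$, the function $\sigma_w(t) \coloneqq w \sigma(t/w)$ satisfies
\begin{equation}
\label{eq:sigma}
    t - w \leq \sigma_w(t) \leq t \quad \text{for all } t \geq 0.
\end{equation}
If $s$ is a regular seminorm in the smooth case, then $\sigma_w \circ s$ is convex, even, and of class $C^k$ on all of $X$, because it vanishes on the open set $\{ s < w/2 \}$.

\section{Means of Infinite Families}
\label{sec:families}

In this section, we isolate conditions under which an infinite family of sets has a regular mean with controlled covering radius. The sets are the \cemph{cylinders} $\{ q_i \leq 1 \}$ of seminorms $q_i$.

\begin{definition}
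\label{def:admissible}
Let $G \in \CK_s(X)$, $g \coloneqq \gauge{\cdot}_G$, and $\lambda \geq 1$. A family $(q_i)_{i \in I}$ of continuous seminorms, together with numbers $w_i > 0$, is \cemph{$\lambda$-admissible} for $G$ if the following conditions hold:
\begin{enumerate}
\item[(A1)] $q_i \leq \lambda g$ for all $i \in I$.
\item[(A2)] For every $x \in X$ with $g(x) = 1$, there is $i \in I$ with $q_i(x) \geq 1 + 4 w_i$.
\item[(A3)] For all $x \in X$ and $\gamma > 0$, there are a neighborhood $V$ of $x$ and a finite set $J \subset I$ such that $q_i \leq g + \gamma$ on $V$ for all $i \notin J$.
\end{enumerate}
\end{definition}

In geometric terms, all cylinders contain $\lambda^{-1} G$, and together they cut off the whole boundary of $G$. Locally, only finitely many of them cut deeper than a prescribed amount.

\begin{proposition}
\label{prop:mean}
Let $(q_i)_{i \in I}$ be $\lambda$-admissible for $G \in \CK_s(X)$. Suppose that each $q_i$ is a sum $s_{i,1} + s_{i,2} + s_{i,3}$ of three regular seminorms. Then there is a regular $M \in \CK_s(X)$ with $\lambda^{-1} G \subset M \subset G$.
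\end{proposition}

\begin{proof}
In the polyhedral case, we take the intersection of the cylinders. Its gauge function $q \coloneqq \sup_i q_i$ satisfies $g < q \leq \lambda g$ on $X \setminus \{0\}$ by (A1) and (A2). In particular, $q$ is an equivalent norm, and the claimed inclusions hold.

Let $x \neq 0$ and $\gamma \coloneqq (q(x) - g(x))/2$. By continuity, $q > g + \gamma$ near $x$. Hence, (A3) shows that $q$ is the maximum of finitely many $q_i$ near $x$. If $E \subset X$ is a finite-dimensional subspace, then the compactness of its unit sphere and homogeneity show that $q$ is the maximum of finitely many $q_i$ on all of $E$. Each $q_i|_E$ is a sum of three maxima of finitely many linear functionals, and so is itself such a maximum. Therefore, $M \coloneqq \{ q \leq 1 \}$ is polyhedral.

In the smooth case, we define
\[
    \widetilde{q}_i \coloneqq \sum_{m=1}^3 \sigma_{w_i} \circ s_{i,m}
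    \quad \text{and} \quad
    \varphi_i(t) \coloneqq 8 \, \sigma \Big( \frac{t-1}{w_i} \Big).
\]
The function $\widetilde{q}_i$ is even, convex, and of class $C^k$ on $X$, and \eqref{eq:sigma} gives
\begin{equation}
\label{eq:qtilde}
    q_i - 3 w_i \leq \widetilde{q}_i \leq q_i.
\end{equation}
The function $\varphi_i$ is smooth, convex, and non-decreasing. It vanishes on $(-\infty,1]$, and $\varphi_i(1+w_i) = 2$. Let
\begin{equation}
\label{eq:mean}
    \Phi \coloneqq \sum_{i \in I} \varphi_i \circ \widetilde{q}_i
    \quad \text{and} \quad
    M \coloneqq \{ \Phi \leq 1 \}.
\end{equation}
As the supremum of its finite partial sums, $\Phi \colon X \to [0,\infty]$ is even, convex, and lower semicontinuous. Thus, $M$ is closed, convex, and symmetric.

By (A1) and \eqref{eq:qtilde}, $\Phi$ vanishes on $\lambda^{-1} G$, so $\lambda^{-1} G \subset M$. If $g(x) = 1$, then (A2) and \eqref{eq:qtilde} provide $i$ with $\widetilde{q}_i(x) \geq 1 + w_i$, so $\Phi(x) \geq 2$. Since $M$ is convex and contains $0$, it follows that $M$ lies in the open set $\Omega \coloneqq \{ g < 1 \} \subset G$.

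Finally, let $x \in \Omega$ and $\gamma \coloneqq (1 - g(x))/2$. Choose $V$ and $J$ as in (A3), with $V$ so small that $g < 1 - \gamma$ on $V$. For $i \notin J$, we then have $\widetilde{q}_i \leq q_i < 1$ on $V$. Hence, $\Phi$ is a finite sum of $C^k$-functions on $V$. This shows that $\Phi$ is of class $C^k$ on $\Omega$, and Lemma~\ref{lem:implicit} completes the proof.
\end{proof}

\begin{remark}
With $\widetilde{q}_i = q_i$ and $\varphi_i(t) = \lambda_i t^p$, formula \eqref{eq:mean} would define a weighted lower $(-p)$-mean of the cylinders. The functions $\varphi_i$ above play the part of large exponents that vary with $i$. Because they vanish on $[0,1]$, the covering radius $R_0(G,M) \leq \lambda$ does not depend on the number of cylinders.
\end{remark}

\section{Harmonic Means of Cylinders}
\label{sec:cylinders}

Our aim in this section is to construct admissible families. We work in the following setting. The space $X$ is nonseparable, and $K \in \CK_s(X)$ has an LUR support function. We abbreviate $\gauge{\cdot} \coloneqq \gauge{\cdot}_K$ and use the same symbol for the dual norm $h_K$. The family $(P_\alpha)_{0 \leq \alpha \leq \mu}$ is a projectional resolution for $\gauge{\cdot}$. Moreover, $|\cdot|$ is a second norm on $X$ with
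\begin{equation}
\label{eq:D}
    \gauge{\cdot} \leq |\cdot| \leq D \gauge{\cdot}
\end{equation}
for some $D \geq 1$. For a fixed $\eps \in (0,1)$, we define
\[
    g_\alpha(x) \coloneqq \gauge{P_\alpha x} + \eps \, |x - P_\alpha x|
    \quad \text{and} \quad
    g(x) \coloneqq \sup_{\alpha \leq \mu} g_\alpha(x).
\]
Thus, $g_\alpha$ is the gauge function of a weighted harmonic mean of two cylinders, and $G \coloneqq \{ g \leq 1 \}$ is the intersection of these means. By (P1) and \eqref{eq:D},
\begin{equation}
\label{eq:g}
    \gauge{\cdot} = g_\mu \leq g \leq (1 + 2D\eps) \gauge{\cdot}.
\end{equation}
In particular, $G \in \CK_s(X)$.

The following lemma is the central observation of the paper. It locates, for each boundary point of $G$, one of the means that has this point on its boundary as well.

\begin{lemma}
\label{lem:jump}
For every $x \in X \setminus \{0\}$, there are $\alpha < \mu$ and $j \in \{0,1\}$ with
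\[
    Q_\alpha x \neq 0
    \quad \text{and} \quad
    g_{\alpha+j}(x) = g(x).
\]
\end{lemma}

\begin{proof}
Let $\delta$ be the least ordinal with $P_\delta x = x$. Then $0 < \delta \leq \mu$, and (P2) gives $g_\beta(x) = \gauge{x}$ for all $\beta \geq \delta$. By (P4), the function $\beta \mapsto g_\beta(x)$ is continuous on the compact space $[0,\mu]$. Its maximizers therefore form a non-empty closed set, which has a largest element.

Suppose first that $g(x) > \gauge{x}$, and let $\alpha$ be the largest maximizer. Then $\alpha < \delta \leq \mu$. If $Q_\alpha x$ were $0$, then $P_{\alpha+1} x = P_\alpha x$, and $\alpha+1$ would be a maximizer as well. Hence, the claim holds with $j = 0$.

Suppose next that $g(x) = \gauge{x}$ and that $\delta = \alpha+1$ is a successor ordinal. Then $Q_\alpha x = x - P_\alpha x \neq 0$ by the minimality of $\delta$, and $g_{\alpha+1}(x) = \gauge{x} = g(x)$. Hence, the claim holds with $j = 1$.

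It remains to show that $g(x) > \gauge{x}$ whenever $\delta$ is a limit ordinal. Choose $f \in X^*$ with $\gauge{f} = 1$ and $f(x) = \gauge{x}$. For $\alpha < \delta$, let $f_\alpha \coloneqq f \circ P_\alpha$. Then $\gauge{f_\alpha} \leq 1$ by (P1), and (P4) shows that
\[
    (f + f_\alpha)(x) = \gauge{x} + f(P_\alpha x) \to 2 \gauge{x}
    \quad \text{as } \alpha \uparrow \delta.
\]
Therefore, $\gauge{f + f_\alpha} \to 2$. Since the dual norm is LUR, there is $\alpha < \delta$ with $\gauge{f - f_\alpha} < \eps$. The vector $y \coloneqq x - P_\alpha x$ is non-zero by the minimality of $\delta$, and $f_\alpha(y) = 0$. Consequently,
\[
    \gauge{P_\alpha x}
    \geq f(x) - f(y)
    = \gauge{x} - (f - f_\alpha)(y)
    > \gauge{x} - \eps \gauge{y}
    \geq \gauge{x} - \eps |y|.
\]
This means $g_\alpha(x) > \gauge{x}$, as required.
\end{proof}

The assumption on the support function of $K$ cannot simply be dropped.

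\begin{example}
Let $X = \ell_1([0,\omega_1))$, let $\gauge{\cdot} = |\cdot|$ be its usual norm, and let $P_\alpha$ be the restriction to $[0,\alpha)$. If $x$ has support $[0,\omega)$, then $g(x) = \gauge{x}$, and this value is attained only for $\alpha \geq \omega$. On the other hand, $Q_\alpha x \neq 0$ holds only for $\alpha < \omega$. So the conclusion of Lemma~\ref{lem:jump} fails.
\end{example}

We now add a third cylinder, which records the jump $Q_\alpha x$, to each of the harmonic means. The resulting gain leaves enough room to replace the first cylinder by a regular one.

\begin{proposition}
\label{prop:step}
In the above setting, suppose that $|\cdot|$ is regular. Suppose further that for every $\beta < \mu$, the regular bodies are dense in $\CK_s(P_\beta X)$. Then there is a regular $M \in \CK_s(X)$ with
\[
    (1 + 2D\eps)^{-2} K \subset M \subset K.
\]
\end{proposition}

\begin{proof}
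For $\beta < \mu$ and $n \in \N$, choose a regular norm $N_{\beta,n}$ on $P_\beta X$ with
\[
    (1 - \eps 4^{-n}) \gauge{y} \leq N_{\beta,n}(y) \leq \gauge{y}
    \quad \text{for all } y \in P_\beta X.
\]
If $P_\beta X = \{0\}$, we take $N_{\beta,n} = 0$. Let $I \coloneqq [0,\mu) \times \{0,1\} \times \N$. For $i = (\alpha,j,n) \in I$, we have $\alpha + j < \mu$ because $\mu$ is a limit ordinal. We may thus define $w_i \coloneqq \eps 4^{-n}$ and
\[
    q_i(x) \coloneqq N_{\alpha+j,n}(P_{\alpha+j} x) + \eps \, |x - P_{\alpha+j} x| + \eps 2^{-n} |Q_\alpha x|.
\]
This is a sum of three regular seminorms, and
\begin{equation}
\label{eq:qi}
    (1 - w_i) \, g_{\alpha+j}(x) + \eps 2^{-n} |Q_\alpha x|
    \leq q_i(x)
    \leq g(x) + \eps 2^{-n} |Q_\alpha x|.
\end{equation}
By (P1) and \eqref{eq:D}, we also have
\begin{equation}
\label{eq:Q}
    |Q_\alpha x| \leq 2D \gauge{x}.
\end{equation}
We claim that $(q_i)_{i \in I}$ is $(1+2D\eps)$-admissible for $G$.

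Condition (A1) follows from \eqref{eq:qi}, \eqref{eq:Q}, and $\gauge{\cdot} \leq g$.

For (A2), let $g(x) = 1$ and take $\alpha$ and $j$ from Lemma~\ref{lem:jump}. Choose $n$ with $2^n |Q_\alpha x| \geq 5$. For $i = (\alpha,j,n)$, the lower bound in \eqref{eq:qi} gives
\[
    q_i(x) \geq 1 - w_i + 2^n |Q_\alpha x| \, w_i \geq 1 + 4 w_i.
\]

For (A3), let $x \in X$ and $\gamma > 0$, and let $V$ be the set of all $y$ with $\gauge{y-x} < \gamma/(4D)$. For $y \in V$ and every $\alpha < \mu$, \eqref{eq:Q} yields
\[
    |Q_\alpha y| \leq |Q_\alpha x| + \frac{\gamma}{2} \leq 2D \gauge{x} + \frac{\gamma}{2}.
\]
Choose $n_0$ with $2^{-n_0} (2D \gauge{x} + \gamma/2) \leq \gamma$. The set $A \coloneqq \{ \alpha : |Q_\alpha x| > \gamma/2 \}$ is finite by Lemma~\ref{lem:c0}. If $n > n_0$ or $\alpha \notin A$, then $\eps 2^{-n} |Q_\alpha y| \leq \gamma$ for all $y \in V$. By the upper bound in \eqref{eq:qi}, condition (A3) therefore holds with $J \coloneqq A \times \{0,1\} \times \{1, \ldots, n_0\}$.

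Proposition~\ref{prop:mean} now provides a regular $M \in \CK_s(X)$ with $(1+2D\eps)^{-1} G \subset M \subset G$. Since $(1+2D\eps)^{-1} K \subset G \subset K$ by \eqref{eq:g}, the proof is complete.
\end{proof}

\section{Approximation of Bodies and Functions}
\label{sec:approx}

We are now in a position to prove the main theorems. The symmetric case is an induction on the density. The general case is then obtained as a section of a symmetric body in $X \times \R$.

\begin{proof}[Proof of Theorems~\ref{thm:smooth} and~\ref{thm:polyhedral} for symmetric $K$]
Regularity is preserved under dilations. It thus suffices to prove the following: if $X$ is WCG and $\CK_s(X)$ contains a regular body, then the regular bodies are dense in $\CK_s(X)$ with respect to $R_0^{\max}$. We use transfinite induction on $\dens(X)$. The separable case is Proposition~\ref{prop:known}~(i).

Let $X$ be nonseparable, assume the claim for all spaces of smaller density, and let $K \in \CK_s(X)$. By Proposition~\ref{prop:known}~(ii) and~(iii) and Lemma~\ref{lem:upper_mean}, $K$ is a limit of symmetric bodies with LUR support functions. We may therefore assume that $h_K$ is LUR. Proposition~\ref{prop:known}~(iv) gives a projectional resolution $(P_\alpha)_{0 \leq \alpha \leq \mu}$ for $\gauge{\cdot}_K$. A multiple $|\cdot|$ of a regular equivalent norm on $X$ satisfies \eqref{eq:D} for some $D$.

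For $\beta < \mu$, the space $P_\beta X$ is WCG, being a continuous linear image of $X$. The restriction of $|\cdot|$ to it is regular, and its density is smaller than that of $X$ by (P3). By the induction hypothesis, the regular bodies are dense in $\CK_s(P_\beta X)$. Hence, for every $\eps \in (0,1)$, Proposition~\ref{prop:step} yields a regular $M \in \CK_s(X)$ with $R_0^{\max}(K,M) \leq (1+2D\eps)^2$. As $D$ does not depend on $\eps$, the claim follows.
\end{proof}

If $X$ is WCG and has a regular equivalent norm $|\cdot|$, then the same is true of $X \times \R$. In the polyhedral case, we can use the norm $\max \{ |x|, |t| \}$. In the smooth case, Lemma~\ref{lem:implicit} applies to $\Phi(x,t) = \sigma(|x|) + \sigma(|t|)$ and $c = 1$.

\begin{proof}[Proof of Theorems~\ref{thm:smooth} and~\ref{thm:polyhedral} for general $K$]
Let $K \in \CK_0(X)$ and $s \coloneqq R_0(K,-K)$, so that $\gauge{-x}_K \leq s \gauge{x}_K$ for all $x$. On $X \times \R$, we consider
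\[
    N(x,t) \coloneqq \max \{ \gauge{x}_K + st, \, \gauge{-x}_K - st \}.
\]
This function is continuous, sublinear, and even. It is bounded from below by $s|t|$ and by $\frac{1}{2}(\gauge{x}_K + \gauge{-x}_K)$. Hence, $N$ is an equivalent norm on $X \times \R$. For $\eta \in (0,1)$, the symmetric case provides a regular norm $\widetilde{N}$ with $(1-\eta) N \leq \widetilde{N} \leq N$. Let
\[
    M \coloneqq \{ x \in X : \widetilde{N}(x,1) \leq 1+s \}.
\]
If $x \in K$, then $\gauge{-x}_K \leq s$, so $N(x,1) \leq 1+s$ and $x \in M$. Conversely, $x \in M$ implies $(1-\eta)(\gauge{x}_K + s) \leq 1+s$. Altogether,
\[
    K \subset M \subset \Big( \frac{1+s}{1-\eta} - s \Big) K,
\]
and the factor tends to $1$ as $\eta \to 0$.

In the polyhedral case, $M$ is polyhedral, since $\widetilde{N}$ is a maximum of finitely many linear functionals on $E \times \R$ for every finite-dimensional subspace $E \subset X$. In the smooth case, $\widetilde{N}(\cdot,1)$ is convex and of class $C^k$ on $X$, and $\widetilde{N}(0,1) \leq s < 1+s$. Thus, $M$ is $C^k$-smooth by Lemma~\ref{lem:implicit}.
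\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functions}]
Let $\gauge{\cdot}$ be the norm of $X$ and $\ell$ a Lipschitz constant of $F$. The formula $x \mapsto \inf_{z \in U} ( F(z) + \ell \gauge{x-z} )$ extends $F$ to a convex $\ell$-Lipschitz function on $X$. For $z \in U$, let $f_z \in X^*$ be a subgradient of this extension at $z$, and define
\[
    p(x,t) \coloneqq \sup_{z \in U} \big( f_z(x) + t \, (F(z) - f_z(z)) \big).
\]
The functionals in the supremum are uniformly bounded, so $p$ is continuous and sublinear on $X \times \R$. Moreover, $p(x,1) = F(x)$ for $x \in U$. Choose $c > 0$ with $F(x) + c \geq \gauge{x} + 1$ for all $x \in U$. Then
\[
    q(x,t) \coloneqq \max \{ p(x,t) + ct, \, \gauge{x} + |t| \}
\]
is the gauge function of a body in $\CK_0(X \times \R)$, and $q(x,1) = F(x) + c$ on $U$. By Theorem~\ref{thm:smooth}, there is a $C^k$-smooth $M \in \CK_0(X \times \R)$ whose gauge function differs from $q$ by at most $\eps$ on the bounded set $U \times \{1\}$. The function $\widetilde{F}(x) \coloneqq \gauge{(x,1)}_M - c$ has the required properties.
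\end{proof}

\begin{remark}
Our argument does not settle the approximation problem for arbitrary Banach spaces. It needs contractive projections for a dense set of norms with LUR dual norms, and so does not apply to $C([0,\omega_1])$, for example. It also gives no bounds on the higher derivatives of the approximating norms that are uniform on the unit sphere.
\end{remark}

\section{Hilbert Spaces}
\label{sec:hilbert}

In this last section, $H$ is a Hilbert space with norm $|\cdot|$ and unit ball $\B$, and we identify $H^*$ with $H$. Since $H$ is reflexive and $\B$ is $C^\infty$-smooth, Theorems~\ref{thm:smooth} and~\ref{thm:functions} apply with $k = \infty$. Both corollaries follow by taking one more mean with the Euclidean structure. We write $\phi^*$ for the Legendre transform of a function $\phi$ and $\mathrm{Id}$ for the identity.

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
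By Theorem~\ref{thm:smooth}, we may assume that $K$ is $C^\infty$-smooth. For $\lambda \in (0,1)$, let $M$ be the lower $(-2)$-mean of $K$ and $\B$ with weights $1-\lambda$ and $\lambda$. Then $M$ is $C^\infty$-smooth, and it is symmetric if $K$ is. Moreover, $R_0^{\max}(K,M) \to 1$ as $\lambda \to 0$, so a dilate of $M$ satisfies the required inclusions for small $\lambda$.

The function $\phi \coloneqq \frac{1}{2} \gauge{\cdot}_M^2$ is differentiable on $H$ with $\nabla \phi(0) = 0$, and $\phi - \frac{\lambda}{2} |\cdot|^2$ is convex. Hence, $\nabla \phi$ is a bijection of $H$, and $\phi''(x) \geq \lambda \, \mathrm{Id}$ is invertible for all $x \neq 0$. By the inverse function theorem, $\psi \coloneqq (\nabla \phi)^{-1}$ is of class $C^\infty$ on $H \setminus \{0\}$. The same is then true of
\[
    \tfrac{1}{2} \gauge{u}_{M^\circ}^2 = \phi^*(u) = \langle u, \psi(u) \rangle - \phi(\psi(u)). \qedhere
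\]
\end{proof}

For the second corollary, we use infimal convolution, the counterpart for functions of the upper $2$-mean. Its use for regularization in Hilbert spaces is familiar from Lasry and Lions \cite{LaLi}. We need the standard fact that a proper lower semicontinuous convex function $\phi$ is finite with a $t$-Lipschitz gradient if and only if $\phi^* - \frac{1}{2t} |\cdot|^2$ is convex; see \cite[Chapter~18]{BaCo}.

\begin{proof}[Proof of Corollary~\ref{cor:gradient}]
We replace $F$ by $F/\ell$ if it is convex, and by $(F + \frac{\ell}{2} |\cdot|^2)/(2\ell)$ otherwise. It is then enough to approximate a convex function $F$ with $1$-Lipschitz gradient by $C^\infty$-functions $\widetilde{F}$ with $0 \leq \widetilde{F}'' \leq \mathrm{Id}$. Moreover, if $|F - \widetilde{F}| \leq \eta \leq 1$ on $(r+1)\B$, then Taylor's formula with step length $\sqrt{\eta}$ gives $|\nabla F - \nabla \widetilde{F}| \leq 3 \sqrt{\eta}$ on $r\B$. So we only need to approximate the values of $F$ on an arbitrary ball $r\B$. Finally, after multiplying $F$ by a number $t < 1$ close to $1$, we may assume that $\nabla F$ is $t$-Lipschitz.

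The function $F^* - \frac{1}{2} |\cdot|^2$ remains convex after subtracting $\frac{1}{2} (\frac{1}{t} - 1) |\cdot|^2$. Its Legendre transform $C$ is therefore a finite convex function with a Lipschitz gradient. From $F^* = C^* + \frac{1}{2} |\cdot|^2$, we obtain
\begin{equation}
\label{eq:moreau}
    F(x) = \min_{y \in H} \Big( C(y) + \frac{1}{2} |x-y|^2 \Big),
\end{equation}
with minimizer $y_x = x - \nabla F(x)$. Choose $r'$ with $y_x \in r' \B$ for all $x \in r\B$, and let $\eta \in (0,\frac{1}{8})$. By Theorem~\ref{thm:functions}, there is a convex $\widetilde{C} \in C^\infty(H)$ with $|C - \widetilde{C}| \leq \eta$ on $(r'+1)\B$. Define $\widetilde{F}$ by \eqref{eq:moreau} with $\widetilde{C}$ in place of $C$.

Let $x \in r\B$. By strong convexity, the expression minimized in \eqref{eq:moreau} is at least $F(x) + \frac{1}{2}$ on the sphere $|y - y_x| = 1$. Since $2\eta < \frac{1}{2}$, the corresponding expression for $\widetilde{C}$ is larger on this sphere than at $y_x$. Being convex, it attains its minimum in $y_x + \B \subset (r'+1)\B$. Consequently, $|F(x) - \widetilde{F}(x)| \leq \eta$.

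For every $x \in H$, the minimizer $\widetilde{y}(x)$ in the definition of $\widetilde{F}(x)$ is the unique solution of $y + \nabla \widetilde{C}(y) = x$. As $\mathrm{Id} + \widetilde{C}''(y) \geq \mathrm{Id}$ is invertible, $\widetilde{y}$ is of class $C^\infty$. From $\nabla \widetilde{F}(x) = x - \widetilde{y}(x)$, we conclude that $\widetilde{F} \in C^\infty(H)$ and
\[
    0 \leq \widetilde{F}''(x) = \mathrm{Id} - \big( \mathrm{Id} + \widetilde{C}''(\widetilde{y}(x)) \big)^{-1} \leq \mathrm{Id}. \qedhere
\]
\end{proof}

\end{document}
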